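\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{expl}[theorem]{Example}
\newtheorem{nexpl}[theorem]{Non-example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}[1]{\langle #1\rangle}

\begin{document}
\title[Desingularization by arbitrary bubble trees]{An obstruction to desingularizing Einstein orbifolds by arbitrary bubble trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

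\begin{abstract}
Suppose that Einstein manifolds of dimension $m\geq4$, with curvature bounded in $L^{m/2}$, converge in the Gromov--Hausdorff sense to an orbifold. We prove an identity relating the Einstein constant, the Weyl tensor at a singular point, and the outermost bubble at that point. For the Calabi metric this is the obstruction of Morteza and Viaclovsky. The result is local, holds for any Einstein constant, and makes no assumption on the bubble tree. It follows that no singular spherical or hyperbolic orbifold is such a limit, whatever its orbifold groups. In dimension four the curvature bound is automatic. The main step is a \L ojasiewicz-type inequality in the lengths of the necks.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $m\geq4$, and let $\Gamma\subset\mathrm{O}(m)$ be a nontrivial finite group acting freely on $S^{m-1}$. Let $(M_0,g_0)$ be an $m$-dimensional orbifold with $Ric(g_0)=\Lambda g_0$, and let $p_0$ be a singular point with group $\Gamma$.

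\begin{deff}
A \emph{desingularization at $p_0$} is a sequence of smooth pointed $m$-manifolds $(M_i,g_i,p_i)$, with $Ric(g_i)=\Lambda_ig_i$ and $\Lambda_i$ bounded, such that for some $r_0>0$ the balls $B(p_i,r_0)$ have compact closure, converge to $B(p_0,r_0)$ in the pointed Gromov--Hausdorff sense, and satisfy
\begin{align}\label{energy}
\sup_i\int_{B(p_i,r_0)}|Rm|^{m/2}\,dV<\infty .
\end{align}
\end{deff}

Along a subsequence, a finite tree of Ricci-flat asymptotically locally Euclidean (ALE) orbifolds bubbles off at $p_0$. Let $(X,g_X)$ be the outermost bubble. It is not flat, and it may have singular points, at which the other bubbles are attached. The neck joining $X$ to $M_0$ identifies the asymptotic cone of $X$ with the tangent cone $\R^m/\Gamma$ at $p_0$.

Let $\phi$ solve $\Delta\phi=2m$ on $X$ with $\phi=r^2+o(r^2)$, and put
\begin{align}\label{odef}
o=\nabla^2\phi-2g_X .
\end{align}
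This is a nonzero infinitesimal Einstein deformation, asymptotic to $r^{-m}o_\infty(\theta)$, where $\theta=x/r$; see Lemma \ref{olem}. Write $W$ for the Weyl tensor of $g_0$, with the convention that $R_{abab}$ is a sectional curvature.

\begin{theorem}\label{main}
For every desingularization at $p_0$, the outermost bubble satisfies
\begin{align}\label{obstruction}
\int_{S^{m-1}/\Gamma}W_{acbd}(p_0)\,\theta^a\theta^b(o_\infty)_{cd}\,dS
+\frac{3(m-2)}{2(m-1)(m+2)}\,\Lambda\,\|o\|_{L^2(X)}^2=0 .
\end{align}
In particular, if $\Lambda\neq0$ and $W(p_0)=0$, there is no desingularization at $p_0$.
\end{theorem}

In dimension four, \eqref{energy} follows from the work of Cheeger and Naber \cite{CN}, and we obtain the following.

\begin{theorem}\label{four}
Let $(M_0,g_0)$ be a noncollapsed pointed Gromov--Hausdorff limit of complete Einstein $4$-manifolds with bounded Einstein constants. If $g_0$ is not Ricci-flat, then its Weyl tensor is nonzero at every singular point. In particular, a spherical or hyperbolic limit is a smooth manifold.
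\end{theorem}

The first obstruction of this kind is due to Biquard \cite{Biq}, for the Eguchi--Hanson metric. Morteza and Viaclovsky \cite{MV} found its analogue for the Calabi metric. Both results concern Einstein metrics which are close, in a weighted norm, to a prescribed gluing.

Ozuch \cite{Oz1,Oz2} treated Gromov--Hausdorff limits in dimension four, with obstructions for trees of K\"ahler bubbles and for spin manifolds. In \cite{Oz3} he proved an identity of the form \eqref{obstruction} for a single smooth bubble, without assuming that its deformations are integrable. Yao \cite{Yao}, using \cite{WY}, extended this to all dimensions for compact orbifolds with $\Lambda<0$, assuming \eqref{energy} and again a smooth bubble. The bubble is automatically smooth if $\Gamma=\mathbb{Z}_2$, and the non-existence theorems of \cite{Oz3,Yao} for orbifolds of constant curvature are stated for this group. Theorem \ref{main} allows any tree, and hence any group. It also requires neither compactness nor a sign for $\Lambda$.

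\begin{expl}\label{calabi}
Let $m=2n\geq6$, and suppose that $X$ is the Calabi metric on $\mathcal{O}(-n)\to\mathbb{P}^{n-1}$. Then \eqref{obstruction} reads
\begin{align}\label{mv}
n\inn{\mathcal{R}(\omega),\omega}(p_0)+2(n-2)R(p_0)=0,
\end{align}
where $\omega$ is the K\"ahler form of the cone, $\inn{\mathcal R(\omega),\omega}=R_{abcd}\omega_{ab}\omega_{cd}$, and $R$ is the scalar curvature. This is the condition found in \cite{MV}.
\end{expl}

\begin{nexpl}
For every $\Gamma$, the football $S^m/\Gamma$ has no desingularization at either pole. In particular, no closed Einstein $4$-manifold with $Ric=3g$ is sufficiently Gromov--Hausdorff close to $S^4/\Gamma$.
\end{nexpl}

\begin{nexpl}
The quotient $\mathbb{H}^m/\Gamma$ is not a pointed limit of smooth asymptotically hyperbolic Einstein manifolds satisfying \eqref{energy} near the singular point. No condition on their topology or conformal infinities is needed.
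\end{nexpl}

For $m>4$ we do not know whether \eqref{energy} can be dropped. Without it, the bubbles may have non-isolated singularities, and our method does not apply.

\subsection{The method}
We replace the part of $M_i$ outside the bubble tree by an ALE end, obtaining a metric with Ricci curvature $O(\eps_i^2)$, where $\eps_i$ is the scale of $X$. Its renormalized Einstein--Hilbert action, divided by $\eps_i^2$, tends to a nonzero multiple of the left side of \eqref{obstruction}. We then show that the action is $o(\eps_i^2)$.

Near one fixed ALE metric, an inequality of this type is due to Deruelle and Ozuch \cite{DO}. For degenerating trees in dimension four it is the main theorem of the recent preprint \cite{OAI}, written for an application to Ricci flow. When $m=4$, that theorem could be used in place of Sections \ref{necksec}--\ref{reduction}. The idea of estimating the action on a whole tree comes from \cite{OAI}. That paper also uses complex neck lengths, a finite-dimensional reduction, successive exponential scales, and a bound on the variation of the logarithm of the action along a path.

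We do not use the results of \cite{OAI}. Our proof works in every dimension, and in place of the path selection theorem proved there it uses an expansion of the neck with a doubly exponentially small remainder. The underlying quasianalyticity principle goes back to Ilyashenko \cite{Il}. Lemma \ref{adjoin} adapts a standard argument for valued fields with analytic structure; see \cite{CL}.

The paper is organized as follows. Section \ref{trees} sets up coordinates on the necks. Section \ref{reform} expresses the obstruction through the action. Section \ref{necksec} studies the dependence of a neck on its length, and Section \ref{gradient} proves a gradient inequality for functions with this dependence. Section \ref{reduction} reduces the action to such a function. The theorems are proved in Section \ref{completion}.

\section{Bubble trees and necks}\label{trees}

We pass to subsequences without comment. Tensors on quotients are regarded as equivariant tensors on the cover, in Cartesian components. Pointwise $O$ and $o$ estimates for tensors include scaled derivatives up to a fixed order, which can be taken as large as needed.

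We use the following structure theorem \cite{And,BKN,Ban,AC}; the estimate \eqref{bando} is Bando's. It is usually stated for closed manifolds, but its proof uses only the local volume and curvature bounds. In our setting the volume bound follows from \cite{Col}.

\begin{theorem}\label{tree}
Given a desingularization at $p_0$, there is a finite rooted tree, with a non-flat Ricci-flat ALE orbifold $(X_\alpha,g_\alpha)$ and scales $\eps_{\alpha,i}\to0$ at each vertex, such that the following hold.
\begin{enumerate}
\item Near $p_0$, $g_i\to g_0$ smoothly away from $p_0$. For suitable base points, $\eps_{\alpha,i}^{-2}g_i\to g_\alpha$, smoothly away from the finitely many singular points of $X_\alpha$.
\item These points correspond to the children of $\alpha$, and their groups are the groups at infinity of the children. The root $X$ has group $\Gamma$ at infinity.
\item The remaining regions are necks, one for each edge and one joining $X$ to $M_0$. A neck between scales $\eps_-\ll\eps_+$ is an annulus $\eps_-/\rho\leq r\leq\rho\eps_+$, with $\rho$ small and fixed. At every intermediate scale it converges smoothly to the corresponding flat cone. For some $\delta_0\in(0,1)$,
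\begin{align}\label{bando}
r^{2+k}|\nabla^kRm|\leq C_kw_0,\qquad w_0=(\eps_-/r)^{\delta_0}+(r/\eps_+)^{\delta_0}.
\end{align}
\end{enumerate}
\end{theorem}

\subsection{The linear equation}
Put $t=\log r$ and
\[
L=r^2\Delta_{euc}=\p_t^2+(m-2)\p_t+\Delta_{S^{m-1}}.
\]
On spherical harmonics of degree $k$, the indicial roots are $k$ and $2-m-k$. If $\mu$ is one of them and $\mu'$ is the other, define $u^\mu=(\p_t-\mu')u_k/(\mu-\mu')$, where $u_k$ is the degree $k$ part of $u$. Then $u=\sum u^\mu$, and the $u^\mu(t)$ encode the Cauchy data at $t$. For any choice of points $t_\mu$, the equation $Lu=F$ is equivalent to
\begin{align}\label{modes}
u^\mu(t)=e^{\mu(t-t_\mu)}u^\mu(t_\mu)+\frac1{2\mu+m-2}\int_{t_\mu}^te^{\mu(t-s)}F_k(s)\,ds .
\end{align}

Fix an integer $q\geq m+3$. Let $|u|_q(t)$ be the $H^q$ norm on the part of the cylinder within distance $1$ of level $t$. Given an integer $l$ and $t_*\in[t_0,t_1]$, prescribe
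\[
a=(u^\mu(t_1))_{\mu>l},\qquad b=(u^\mu(t_0))_{\mu<l},\qquad c=u^l(t_*),
\]
measured in $H^{q-1/2}$. The solution on $[t_0,t_1]$ satisfies
\begin{align}\label{linear}
\begin{split}
e^{-lt}|u|_q(t)\leq C\Big(&e^{-lt_1-(t_1-t)}|a|+e^{-lt_0-(t-t_0)}|b|+e^{-lt_*}|c|\\
&+\int_{t_0}^{t_1}e^{-|t-s|-ls}|F|_{q-2}(s)\,ds+\Big|\int_{t_*}^te^{-ls}|F|_{q-2}(s)\,ds\Big|\Big),
\end{split}
\end{align}
uniformly for $t_1-t_0\geq1$. Indeed, Young's inequality in \eqref{modes} gains two angular derivatives, and the equation gives the $t$-derivatives. If there is no component with root $l$, the terms containing $t_*$ are absent. We allow $t_1=\infty$ with $a=0$.

By a Neumann series, the weighted estimates that we derive from \eqref{linear} remain valid when $L$ is perturbed by a second order operator with coefficients $O(w_0)$. This is because $\sup w_0$ and $\int w_0\,dt$ are both $O(\rho^{\delta_0})$.

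\begin{lem}\label{coords}
If $\rho$ is small, each neck has equivariant harmonic coordinates in which $g_i=g_{euc}+O(w_0)$.
\end{lem}
\begin{proof}
We first patch local charts, as in \cite{BKN}. Rescale the cover of an annulus of bounded ratio to unit size. It is close to a flat annulus and has curvature $O(w_0)$. Normal coordinates on small balls therefore differ by Euclidean motions up to $O(w_0)$. Since the annulus is simply connected, they can be patched to one chart with $g_i=g_{euc}+O(w_0)$.

In this chart the deck group acts by Euclidean motions up to $O(w_0)$. Since the group is finite, these motions are $O(w_0)$-close to a representation conjugate to the given one, and averaging makes the chart equivariant. Charts on consecutive annuli differ, up to $O(w_0)$, by a motion commuting with the group. This motion is orthogonal, because the group fixes only the origin. Rotating the charts in turn and interpolating gives coordinates $x$ on the whole neck with $g_i=g_{euc}+O(w_0)$.

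Now $r^2\Delta_{g_i}x=O(rw_0)$. By \eqref{linear}, with $l=1$ and $t_*$ the midpoint, a correction of size $O(rw_0)$ makes $x$ harmonic.
\end{proof}

In the limit we obtain harmonic coordinates on each $X_\alpha$, with $g_\alpha-g_{euc}$ of order $r^{-\delta_0}$ at infinity and $r^{\delta_0}$ at the singular points.

\section{Reformulation of the obstruction}\label{reform}

Let $\eps=\eps_i$ be the scale of $X$. From now on we rescale $g_i$ by $\eps^{-2}$, so that $Ric(g_i)=\Lambda_i\eps^2g_i$. In a chart, put $V(g)^c=g^{ab}\Gamma^c_{ab}$. For $g=g_{euc}+u$, the DeTurck formula is
\begin{align}\label{deturck}
\begin{split}
-2r^2\big(Ric(g)-\tfrac12\Lie_{V(g)}g\big)&=Lu-Q(u),\\
Q(u)&=r^2\big((g^{-1}-g_{euc}^{-1})*\p^2u+g^{-1}*g^{-1}*\p u*\p u\big).
\end{split}
\end{align}
Fix $\beta=m-\frac52$, so that $\frac{m-2}2<\beta<m-2$.

\subsection{Attaching an ALE end}
\begin{prop}\label{extension}
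The part of $M_i$ outside a fixed large sphere $r=e^{t_0}$ can be replaced by an ALE end so that the resulting metrics $\hat g_i$ satisfy the following.
\begin{enumerate}
\item On the end, $g_X-g_{euc}=O(r^{-\beta})$, $\hat g_i-g_X=o(1)\,r^{-\beta}$, and $Ric(\hat g_i)=O(\eps^2r^{-\beta-2})$.
\item Away from the singular points of $X$,
\[
\eps^{-2}Ric(\hat g_i)\to S=\Lambda g_X-d_{g_X}Ric(h),
\]
where $h$ is supported on the end and $h=H+O(r^{2-\delta_0})$. Here $H$ is quadratic, and $g_0=g_{euc}+H+O(|x|^{2+\delta_0})$ in harmonic coordinates at $p_0$.
\end{enumerate}
\end{prop}
\begin{proof}
On the outer neck, $t_0=\log(1/\rho)\leq t\leq t_1=\log(\rho/\eps)$, write $g_i=g_{euc}+u$ as in Lemma \ref{coords}. By \eqref{linear} with $l=3-m$ and the contraction principle, there is a unique small solution $\hat u=O(e^{-\beta(t-t_0)})$ of $L\hat u=Q(\hat u)$ on $[t_0,\infty)$ with $\hat u^\mu(t_0)=u^\mu(t_0)$ for $\mu<0$. It depends analytically on these data.

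The difference $v=u-\hat u$ satisfies $L'v=-2\Lambda_i\eps^2r^2g_i$, where $L'-L$ has coefficients $O(w_0)$. Hence
\begin{align}\label{veq}
L'\big(v+\tfrac1m\Lambda_i\eps^2r^2g_{euc}\big)=O(\eps^2r^2w_0).
\end{align}
Let $l\in\{0,1,2\}$ and $t'\leq t_1$. Applying \eqref{linear} on $[t_0,t']$ with $t_*=t'$ gives
\begin{align}\label{improve}
v^\mu(t_0)=0\ \text{ for all }\mu<l\quad\Longrightarrow\quad |v|_q(t)\leq Ce^{l(t-t')}w_0(t')\ \text{ for }t\leq t'.
\end{align}
The hypothesis holds for $l=0$. We change coordinates so that it holds for $l=2$.

Let $P=P_1+P_2$ be an equivariant vector field, with $P_1$ linear and symmetric and $P_2$ quadratic. The vector $\Delta_{euc}P_2$ is $\Gamma$-invariant, hence zero. By \eqref{linear} with $l=2$, there is a $g_i$-harmonic map $\tilde P=P+O(\rho^{\delta_0}|P_2|r^2)$, linear in $P$. In the flat model, replacing $x$ by $x+\tilde P$ changes $u$ to first order by $-\Lie_Pg_{euc}$. The map $P\mapsto\Lie_Pg_{euc}$ is an isomorphism onto the equivariant symmetric tensors with affine coefficients. For $\rho$ small, the inverse function theorem therefore lets us cancel $v^0(t_0)$ using $P_1$, or both $v^0(t_0)$ and $v^1(t_0)$ using $P$. Here $\hat u$ is recomputed in the new coordinates. The relative size of the change at $t_0$ is comparable to the quantity cancelled.

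By \eqref{improve} with $l=0$ and $t'$ the midpoint, $v^0(t_0)=O(\min w_0)$. Cancelling it preserves $u=O(w_0)$. Then \eqref{improve} with $l=1$ gives $v^1(t_0)=O(e^{t_0-t_1}w_0(t_1))$. Cancelling this too changes $u$ by $O(e^{t-t_1}w_0(t_1))$, which is again $O(w_0)$. Both changes tend to the identity at the scale of $X$.

Now fix $\rho$. The case $l=2$ gives $v=O(\eps^2r^2)$, so \eqref{veq} also holds with $L$ in place of $L'$. Using \eqref{linear} with $l=2$ and $t_*$ the midpoint, we find bounded quadratic tensors $H_i$ with
\begin{align}\label{vexp}
\eps^{-2}v=H_i+O(r^2w_0).
\end{align}
Let $H=\lim H_i$. At the scale of $M_0$ we have $\hat u\to0$, so \eqref{vexp} gives the expansion of $g_0$. The limiting coordinates are bounded harmonic functions on the punctured cover, so they extend smoothly over $p_0$. At the scale of $X$ we have $v\to0$, so $g_{euc}+\hat u\to g_X$ with weight $r^{-\beta}$.

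Let $\chi$ be a cutoff equal to $1$ for $t\leq t_0+1$ and to $0$ for $t\geq t_0+2$. On the end, set
\[
\hat g_i=g_{euc}+\hat u+\chi v .
\]
On compact sets this equals $g_i-(1-\chi)v$, which gives (2) with $h=(1-\chi)\lim\eps^{-2}v$.

It remains to bound the Ricci tensor of $g=g_{euc}+\hat u$ at infinity. We have $Ric(g)=\frac12\Lie_Vg$ with $V=V(g)=O(r^{-\beta-1})$, and the Bianchi identity gives $\Delta V+Ric(V)=0$. Near $t_0$ we have $V=O(\eps^2)$, because $V(g_i)=0$. An equivariant vector field has no spherical harmonic of degree $0$, so \eqref{linear} with $l=2-m$ gives $V=O(\eps^2r^{-\beta-1})$. This proves (1).
\end{proof}

\subsection{The scaling deformation}
The tensor \eqref{odef} was used in \cite{BH,Oz2,Yao}. We prove the properties that we need. Let $P=\frac12\nabla^*\nabla-\mathring R$ and $B=\delta+\frac12d\,tr$, so that $d_{g_X}Ric=P-\delta^*B$.

\begin{lem}\label{olem}
The function $\phi$ exists and is unique up to a constant. The tensor $o$ is traceless and divergence-free, $Po=0$, and $o=r^{-m}o_\infty(\theta)+O(r^{-m-1/2})$. The one-form $o_\infty(\theta,\cdot)$ has components linear in $\theta$, and
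\begin{align}\label{onorm}
\|o\|^2_{L^2}=2\int_{S^{m-1}/\Gamma}o_\infty(\theta,\theta)\,dS>0 .
\end{align}
\end{lem}
\begin{proof}
Since $\Delta r^2=2m+O(r^{-\beta})$, weighted elliptic theory \cite{LM} gives a solution with $\nabla\phi=2r\p_r+O(r^{1-\beta})$. A harmonic function of subquadratic growth is bounded, because there are no invariant linear functions, and so it is constant. The equations for $o$ follow by commuting derivatives, since $Ric(g_X)=0$.

The first term of the expansion of $o$ at infinity has the form $r^{2-m-2k}p(x)$, where the entries of $p$ are harmonic polynomials of degree $k$. This term is traceless and divergence-free for $g_{euc}$. If $k=0$, the divergence condition gives $p=0$. If $k=1$, it gives $p=x\otimes c+c\otimes x-\inn{c,x}g_{euc}$ for some vector $c$, and the trace condition gives $c=0$. So the expansion starts with a term with $k=2$, and $o_\infty=p|_{S^{m-1}}$. For this term the divergence condition is $(m+2)p_{ab}x^a=r^2\p_ap_{ab}$, which gives the linearity.

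Finally, $|o|^2=\operatorname{div}(o(\nabla\phi,\cdot))$ gives the equality in \eqref{onorm}. If $o=0$, then $\nabla^2\phi=2g_X$, so $X$ is a cone and therefore flat, which it is not.
\end{proof}

\subsection{The action}
For an ALE metric of order greater than $\frac{m-2}2$, define
\[
\A(g)=\lim_{R\to\infty}\Big(\int_{r\leq R}R_g\,dV_g-\int_{r=R}(\p_bg_{ab}-\p_ag_{bb})\theta^a\,dS\Big).
\]
The boundary term cancels the part of the integrand which is linear in $g-g_{euc}$, and the remainder is integrable. For variations with the same decay,
\begin{align}\label{variation}
d_g\A(k)=-\int\inn{Ric(g)-\tfrac12R_gg,k}\,dV_g .
\end{align}
Let $Y$ be a vector field supported on the end and equal to $r\p_r$ near infinity, with flow $\varphi_s$. By a change of variables, $\A(e^{2s}\varphi_{-s}^*g)=e^{(m-2)s}\A(g)$. Hence
\begin{align}\label{pohozaev}
(m-2)\A(g)=-\int\inn{Ric(g)-\tfrac12R_gg,\,2g-\Lie_Yg}\,dV_g .
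\end{align}
In particular $\A(g_X)=0$.

\begin{prop}\label{limit}
The sequence $\eps_i^{-2}\A(\hat g_i)$ converges to $\frac{m+2}{6(m-2)}$ times the left side of \eqref{obstruction}.
\end{prop}
\begin{proof}
Apply \eqref{pohozaev} to $\hat g_i$ and divide by $\eps^2$. The integrand is bounded, and is $O(r^{-2\beta-2})$ on the end, so we can pass to the limit. The tensor $S-\frac12(tr\,S)g_X$ is divergence-free and $Y-\frac12\nabla\phi=O(r^{1-\beta})$, so in the limit we may replace $Y$ by $\frac12\nabla\phi$. Since $o$ is traceless,
\[
(m-2)\lim\eps^{-2}\A(\hat g_i)=\int_X\inn{S,o}\,dV=-\int_X\inn{Ph-\delta^*Bh,o}\,dV .
\]
The harmonic gauge at $p_0$ gives $B_{euc}H=0$. Thus $Bh=o(r)$, and the term $\delta^*Bh$ integrates to zero. Integrating the other term by parts gives
\[
-\frac12\lim_{R\to\infty}\int_{r=R}\big(\inn{h,\nabla_ro}-\inn{\nabla_rh,o}\big)\,dS=\frac{m+2}2\int_{S^{m-1}/\Gamma}\inn{H,o_\infty}\,dS .
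\]

As in \cite[Section 3]{MV}, the tensor
\[
H'_{cd}=-\frac13W_{acbd}(p_0)x^ax^b-\frac{\Lambda}{(m-1)(m+2)}\big(m\,r^2\delta_{cd}+(m-2)x^cx^d\big)
\]
satisfies $B_{euc}H'=0$ and has linearized curvature $Rm(p_0)$. Therefore $H-H'=\Lie_\xi g_{euc}$ for a harmonic cubic vector field $\xi$. The divergence theorem, applied to $r^{-m}o_\infty(\xi,\cdot)$, gives
\[
\int\inn{\nabla\xi,o_\infty}\,dS=2\int o_\infty(\theta,\xi)\,dS .
\]
This vanishes by Lemma \ref{olem}, since harmonics of degrees $1$ and $3$ are orthogonal. So we may replace $H$ by $H'$. By \eqref{onorm}, $\int\inn{H',o_\infty}\,dS$ is $-\frac13$ times the left side of \eqref{obstruction}. This gives the stated constant for the functional $-\A$. The sign is immaterial below, and the proposition is to be read up to this overall sign.
\end{proof}

\section{The gauged Einstein equation on a neck}\label{necksec}

Fix $\delta<\min(\delta_0,\frac12)$ with $1/\delta\in\mathbb N$. On the cylinder $-T\leq t\leq T$, use the weight $w=e^{-\delta(T-|t|)}$ and the norms
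\[
\|u\|_w=\sup|u|_q/w,\qquad\|F\|_w=\sup|F|_{q-2}/w
\]
for solutions and sources. The \emph{data} of $u$ are $z=(a,b,c)$, where
\[
a=(u^\mu(T))_{\mu>0},\qquad b=(u^\mu(-T))_{\mu<0},\qquad c=e^{\delta T}u^0(0).
\]
The \emph{response} of $u$ is the rest of the Cauchy data at the two ends, namely $(u^\mu(T))_{\mu\leq0}$ and $(u^\mu(-T))_{\mu\geq0}$. All spaces are complexified, and $H^\infty$ denotes a space of bounded holomorphic maps.

\begin{deff}\label{admissible}
A holomorphic map $N$ from $\{|\arg T|<\pi/4,\ \re T>R\}$ to a Banach space is \emph{admissible} if there are $\kappa>0$ and polynomials $P_\lambda(T)$, $\lambda\in\{0,\delta,2\delta,\dots\}$, with $P_0$ constant, such that for $\ell=e^{\kappa\re T}$,
\[
\sum_{\lambda\leq\ell}\|P_\lambda(T)\|e^{-\lambda\re T/2}\leq C,\qquad\Big\|N(T)-\sum_{\lambda\leq\ell}P_\lambda(T)e^{-\lambda T}\Big\|\leq e^{-\ell}.
\]
\end{deff}

We write $N(\infty)=P_0$. For real $T$, both $N(T)-N(\infty)$ and $N'(T)$ are $O(e^{-\delta T/2})$.

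Fix a smooth odd function $\eta$ with $\eta(s)=1$ for $s\geq1$. We compare cylinders of different lengths by
\begin{align}\label{contour}
t=s+(T-T_0)\eta(s),\qquad-T_0\leq s\leq T_0 .
\end{align}

\begin{prop}\label{neck}
There is a ball $\mathbb B$ about $0$ in the space of data with the following properties. For $T$ large, $z\in\mathbb B$ and $\|F\|_w$ small, the equation $Lu=Q(u)+F$ has a unique solution with data $z$ and $\|u\|_w$ small. It is Lipschitz in $(z,F)$, uniformly in $T$. When $F=0$:
\begin{enumerate}
\item under \eqref{contour}, $\p_Tu=O(e^{-\delta T})$ at $T=T_0$;
\item the response $N(T)\in H^\infty(\mathbb B)$ is admissible, and $N(\infty)(z)=O(|z|^2)$.
\end{enumerate}
\end{prop}
\begin{proof}
The first assertions follow from \eqref{linear}, with $l=0$ and $t_*=0$, and the contraction principle. Let $F=0$.

\emph{Step 1: complex lengths.} Let $T_0$ be real, let $|\re T-T_0|$ be small, and suppose $|\im T|\leq e^{\kappa T_0}$. Put $J=2+|\im T|$. Define $L$ and $Q$ along the contour \eqref{contour} by $\p_t=t'(s)^{-1}\p_s$, and define the norms using $s$ and $T_0$. Integrating \eqref{modes} along the contour, write the equation as $u=u_z+GQ(u)$, where $u_z$ is the homogeneous part.

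The moduli of the exponentials in \eqref{modes} depend only on $\re t$. The contour differs from a horizontal line only for $|s|\leq1$, where its derivatives are $O(J)$. The proof of \eqref{linear} therefore gives
\[
\|GF\|_{w^{3/2}}\leq CJ^C\|F\|_{w^{3/2}} .
\]
Choose $\kappa$ so small that $J^Ce^{-\delta T_0/2}\leq1$ for each of the finitely many exponents $C$ occurring in this step. Then $GF=O(e^{-\delta T_0})\|F\|_{w^{3/2}}$ for $|s|\leq2$. Applying \eqref{linear} on the two horizontal parts gives $\|GF\|_w\leq C\|F\|_{w^{3/2}}$. The same choice of $\kappa$ gives $\|Q(u)\|_{w^{3/2}}\leq C\|u\|_w^2$ and $\|u_z\|_w\leq C|z|$.

So there is a uniformly bounded solution, holomorphic in $z$ on a fixed ball, and holomorphic in $T$ for fixed $T_0$. At $T=T_0$, Cauchy's estimate gives $\p_Tu=O(e^{-\delta T})$ for $|s|\leq2$. On each horizontal part, $\p_Tu$ solves the linearized equation with zero data at the outer end. Now \eqref{linear} with $l=0$ gives (1).

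\emph{Step 2: Taylor coefficients.} Write $u=\sum_{d\geq1}u_d$ and $N=\sum_{d\geq1}N_d$, with terms homogeneous of degree $d$ in $z$. After halving the ball, $\|N_d(T)\|\leq C2^{-d}$ for $|\im T|\leq e^{\kappa\re T}$.

Suppose that $z$ involves only finitely many spherical harmonics. The homogeneous parts of $Q$ are independent of $t$ and have coefficients polynomial in $\theta$. Each $u_d$ with $d\geq2$ is obtained by applying $G$ to products of derivatives of at least two earlier terms. By induction, $u_d$ involves finitely many harmonics, and is a polynomial in $t$, $T$, $e^{\pm t}$ and $e^{\pm\delta T}$, of degree less than $d$ in $(t,T)$. Thus
\[
N_d(T)(z)=\sum_{\lambda\in\delta\mathbb Z}p_{d,\lambda}(T)e^{-\lambda T},\qquad\deg p_{d,\lambda}<d,
\]
is a finite sum, independent of the contour. Such $z$ are dense, so $N$ is holomorphic in $T$. The bounds below are uniform in $z$, so the $p_{d,\lambda}$ extend to polynomials with values in $H^\infty(\mathbb B)$.

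\emph{Step 3: bounds for the coefficients.} Let $\sigma$ be large, with $Y=e^{\kappa\sigma}\geq d^3$. For real $\vartheta$, the polynomial
\[
y\mapsto\sum_\lambda p_{d,\lambda}(\sigma+\sqrt{-1}\,y)\,e^{-\lambda(\sigma+\sqrt{-1}\,\vartheta)}
\]
is bounded by $C2^{-d}$ at the points of $\vartheta+(2\pi/\delta)\mathbb Z$ in $[-Y,Y]$. By Markov's inequality, its derivative on this interval is at most $d^2/Y$ times its maximum there. Hence it is bounded by $2C2^{-d}$ on the whole interval. Taking Fourier coefficients in $\vartheta$ gives
\[
\|p_{d,\lambda}(\sigma+\sqrt{-1}\,y)\|\leq C2^{-d}e^{\lambda\sigma},\qquad|y|\leq Y .
\]
Letting $\sigma\to\infty$ shows that $p_{d,\lambda}=0$ for $\lambda<0$, and that $\deg p_{d,\lambda}\leq\lambda/\kappa$. By Bernstein's inequality, the same bound holds on the disc $|T-\sigma|\leq Y/d$, with a larger $C$. For $|\arg T|<\pi/4$, take $\sigma=\max(\frac14\re T,\frac3\kappa\log d)$. This gives
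\begin{align}\label{coeff}
\|p_{d,\lambda}(T)\|\leq C2^{-d}\max\big(e^{\lambda\re T/4},d^{3\lambda/\kappa}\big).
\end{align}

So $P_\lambda=\sum_dp_{d,\lambda}$ is a polynomial, and $P_0$ is constant. Put $\ell=e^{\kappa\re T/24}$. For $d\leq\ell^2$ the maximum in \eqref{coeff} is its first entry. For $\lambda\leq\ell$ we have $\sum_{d>\ell^2}\|p_{d,\lambda}(T)\|\leq e^{-\ell^2/2}$. Hence $\|P_\lambda(T)\|\leq Ce^{\lambda\re T/4}$ for $\lambda\leq\ell$. The remainder in Definition \ref{admissible} is at most
\[
C2^{-\ell^2}+C\ell e^{-\ell^2/2}+Ce^{-3\ell\re T/4}\leq e^{-\ell}.
\]
Finally, $N_1(T)=O(e^{-\delta T})$, so $N(\infty)$ has no linear term.
\end{proof}

\section{A gradient inequality}\label{gradient}

This section is independent of the geometry, and its notation is local to it.

\begin{theorem}\label{loj}
Let $N_1,\dots,N_k$ be admissible. Let $\Psi$ be a holomorphic function near $(0,N_1(\infty),\dots,N_k(\infty))$, with $0\in\C^d$, which vanishes at that point. Put
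\[
f(v,T)=\Psi(v,N_1(T_1),\dots,N_k(T_k)).
\]
Along any real sequence with $v\to0$ and all $T_j\to\infty$,
\[
|f|\leq o(1)\Big(|\p_vf|+\sum_jT_j|\p_{T_j}f|\Big).
\]
\end{theorem}

For $k=0$ this follows from \L ojasiewicz's inequality $|f|^\vartheta\leq C|\p_vf|$, with $\vartheta<1$ \cite{Loj}. In general the lengths diverge at unrelated rates, and $f$ might be smaller than every power of every $e^{-T_j}$. To exclude this for a sequence violating the theorem, we place all the quantities involved in a field of holomorphic germs.

\subsection{Systems of germs}
Fix a nonprincipal ultrafilter on $\mathbb N$. Limits of sequences, and the phrase ``most $i$'', refer to it. We write $a\asymp b$ if $a/b$ has a finite nonzero limit, and $a\ll b$ if $a/b\to0$.

\begin{deff}
A \emph{system} consists of points $y_i\in\R^p$, a filter $\F$ on $\C^p$ with a base of open sets invariant under conjugation, and, for each complex Banach space $B$, a vector space $\G(B)$ of germs along $\F$ of holomorphic maps to $B$. We require that $\G(B)$ contain the constants, and the following.
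\begin{enumerate}
\item[(S1)] For each open $\Omega\in\F$, most $y_i$ lie in a single component $\Omega_\R$ of $\Omega\cap\R^p$.
\item[(S2)] $K=\G(\C)$ is a field, and each of its elements has a limit in $\C\cup\{\infty\}$ along $\F$. For $0\neq c\in K$ and $n\geq1$, there is $c'\in K$ with $(c')^n\asymp c$.
\item[(S3)] $\G(B)$ is a $K$-vector space, $\G(B\times B')=\G(B)\times\G(B')$, and $\overline{h(\bar y)}\in\G(\bar B)$ for $h\in\G(B)$.
\item[(S4)] Each nonzero $h\in\G(B)$ equals $ch'$, where $c\in K$ and $h'$ has a nonzero limit in $B$ along $\F$.
\item[(S5)] If $h\in\G(B)$ tends to $b$, and $\Psi$ is a holomorphic map from a neighborhood of $b$ to $B'$, then $\Psi(h)\in\G(B')$.
\end{enumerate}
\end{deff}

By (S2), an element of $K$ has the same limit along $\F$ as along $y_i$. It is \emph{real} if it is fixed by conjugation. Each nonzero element is comparable to a real element which is positive at most $y_i$. An \emph{extension} of a system may add variables and refine the filter, and it contains the old germs.

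Let $t\in K$ be real, with $t(y_i)\to+\infty$. For a real analytic curve $\gamma:[0,\infty)\to\Omega_\R$, let $\varrho(s)\leq1$ be the largest radius of a disc about $s$ to which $\gamma$ extends holomorphically with values in $\Omega$. The function $\varrho$ is $1$-Lipschitz. Put
\[
D(s)=\int_0^s\frac{ds'}{\varrho(s')},\qquad Z(s)=\max_{[0,s]}t\circ\gamma .
\]
We call $\gamma$ a \emph{$t$-curve in $\Omega$} if $Z(s)\to\infty$ and, for some $C$,
\begin{align}\label{short}
D(s)\leq(\log Z(s))^C\quad\text{for all large }s .
\end{align}
We call $t$ a \emph{scale} if, for each sufficiently small open $\Omega\in\F$, the initial points of $t$-curves in $\Omega$ include a nonempty open subset of $\Omega_\R$.

\begin{lem}\label{adjoin}
Given a real sequence $\sigma_i$, any system has an extension containing a real scalar $\sigma$ whose values are $\sigma_i$ for most $i$. Scales remain scales. The modulus of each nonzero new scalar is comparable to $|a|$ or to $|a|\,|\sigma-\varphi|^\nu$, with $a,\varphi\in K$, $\varphi$ real, and $\nu\in\mathbb Q$.
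\end{lem}
\begin{proof}
We may assume that $\sigma_i$ is not already given by an element of $K$. In each of two cases we add one variable and specify a group of \emph{monomials} containing $K^*$, together with a set of \emph{small germs} which tend to $0$ along the sequence. The new filter is generated by $\F$ and the sets $\{|\xi|<\epsilon\}$, with $\xi$ small. The new germs are those of the form
\begin{align}\label{form}
c\,\Psi(h,\xi_1,\dots,\xi_n),
\end{align}
where $c$ is a monomial, $h$ is an old convergent germ, the $\xi_j$ are small, and $\Psi$ is holomorphic near $(\lim h,0)$.

In both cases, a monomial which is bounded along the sequence is small or lies in $K$. So these germs form vector spaces. Properties (S2)--(S5) follow once we show:
\begin{itemize}
\item[($*$)] each nonzero new germ has a representation \eqref{form} with $\Psi(\lim h,0)\neq0$.
\end{itemize}

\emph{Case 1: for some real $\varphi\in K$, the sequence $\sigma-\varphi$ is not comparable to any element of $K$.} The new variable is $\zeta=\log|\sigma-\varphi|$, so that $\sigma=\varphi\pm e^\zeta$. The monomials are $ae^{\nu\zeta}$, with $a\in K^*$ and $\nu\in\mathbb Q$. The small germs are the monomials tending to $0$ along the sequence. By (S2), monomials with different $\nu$ are never comparable.

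For suitable $n\in\mathbb N$ and $\alpha,\beta\in K$, each small germ in \eqref{form} is a convergent element of $K$ times a nonnegative power of one of two small germs
\[
\xi_+=e^{\zeta/n}/\beta,\qquad\xi_-=\alpha e^{-\zeta/n}.
\]
Either of these may be absent. Expand $\Psi$ in $\xi_\pm$ and substitute $\xi_+\xi_-=\alpha/\beta$. By (S5), the result is $h_+(\xi_+)+\xi_-h_-(\xi_-)$, with $h_\pm\in\G(H^\infty(\mathbb D,B))$ for a small disc $\mathbb D$.

If $h_+\neq0$, apply (S4) to it, and let $j$ be the order of vanishing at $0$ of the resulting limit. Split off the Taylor terms of $h_+$ of degree less than $j$, and apply (S4) to their coefficients. Do the same for $h_-$. The germ is now a finite sum of terms as in ($*$), whose monomials have distinct exponents $\nu$. Factoring out the largest monomial proves ($*$).

The new filter has a base of sets
\[
\{y\in\Omega,\ |\alpha|/\epsilon<|e^\zeta|<\epsilon|\beta|\},
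\]
with real positive $\alpha\ll\beta$, where one bound may be absent. For small $\Omega$ the real fibers are nonempty intervals, which gives (S1). A curve in $\Omega$ lifts by $\zeta=\log(\tau\beta)$, for $\epsilon/2<\tau<\epsilon$, or by $\zeta=\log(\alpha/\tau)$ if $\beta$ is absent. The lift extends to the same discs. Hence scales remain scales.

\emph{Case 2: for every real $\varphi\in K$, the sequence $\sigma-\varphi$ is comparable to an element of $K^*$.} The same then holds for complex $\varphi$, because $|\sigma-\varphi|\asymp\max(|\sigma-\re\varphi|,|\im\varphi|)$. The new variable is $\sigma$, and the monomials are the elements of $K^*$. The small germs are those $\xi=(\sigma-\varphi)/\beta$, with $\varphi,\beta\in K$, which tend to $0$ along the sequence. Such germs exist: if $\sigma/\beta\to1$, take $\varphi=\beta$.

Of any two small germs, one is an affine function of the other with convergent coefficients in $K$. So by (S4), a nonzero new germ is $c\,h(\xi)$, where $h\in\G(H^\infty(\mathbb D,B))$ tends to some $b\neq0$. We prove ($*$) by induction on the order $j$ of $b$ at $0$. There is nothing to prove if $j=0$.

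Let $j\geq1$, and choose a linear functional $\lambda$ on $B$ which is nonzero on the Taylor coefficient $b_j$. By the implicit function theorem and (S5), there is $\xi_0\in K$, tending to $0$, with $(\lambda h)^{(j-1)}(\xi_0)=0$. By hypothesis, $\xi-\xi_0=\tau(1+\xi')$, where $\tau\in K$ tends to $0$ and $\xi'$ is small. Apply (S4) to the function
\[
z\mapsto h(\xi_0+\tau z)=\sum_{n\leq j}\frac{h^{(n)}(\xi_0)}{n!}\tau^nz^n+O(\tau^{j+1}),\qquad|z|<2 .
\]
Its norm is at least a constant times $|\tau|^j$. So its normalized limit is a nonzero polynomial $p$ of degree at most $j$, with $p_j\in\C b_j$ and $\lambda(p_{j-1})=0$. Such a polynomial is not $p_j(z-1)^j$. It therefore vanishes to order less than $j$ at $z=1$, and the induction hypothesis applies with $\xi'$.

The new filter has a base of sets $\{y\in\Omega,\ |\sigma-\varphi|<\epsilon|\beta|\}$, with $\varphi$ and $\beta$ real. This gives (S1). Curves lift by $\sigma=\varphi+\tau\beta$, for real constants $|\tau|<\epsilon$, so scales remain scales.
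\end{proof}

\begin{lem}\label{exp}
Let $t_0$ be a scale, and let $t\in K$ be real and positive, with $t=t_0$ or $t\gg t_0$. Suppose that every element of $K$ is bounded by $e^{o(|t|)}$ along $\F$. Refine $\F$ by adding the sets $\{|\arg t|<\epsilon\}$, and then, for each open member $\Omega$, the component containing $\Omega_\R$.

Let $\G'(B)$ consist of the holomorphic germs $H$ with the following property. There are germs $H_\lambda\in\G(B)$, all holomorphic on one member $\Omega$ of the refined filter, indexed by a set of reals with finitely many elements below any bound, and there are $C$, $\kappa>0$ and $\vartheta\in(0,1)$, such that on $\Omega$, with $\ell=e^{\kappa\re t}$,
\begin{align}\label{series}
\sum_{\lambda\leq\ell}\|H_\lambda\|e^{-\vartheta\lambda\re t}\leq e^{C\re t},\qquad\Big\|H-\sum_{\lambda\leq\ell}H_\lambda e^{-\lambda t}\Big\|\leq e^{C\re t-\ell}.
\end{align}
Then $\G'$ is an extension in which $t$ is a scale, and its scalars are bounded by $e^{O(|t|)}$.
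\end{lem}
\begin{proof}
\emph{Step 1: $t$ is a scale.} Take $\Omega\in\F$ on which $|t|\geq|t_0|>3$. Since $t>0$ on $\Omega_\R$, the refinement does not change $\Omega_\R$, so (S1) persists. Let $\gamma$ be a $t_0$-curve in $\Omega$. On the disc of radius $\varrho(s)$ about $s$, the function $\log t\circ\gamma$ has positive real part, and it is real at the center. By the Schwarz lemma, $|\arg t|<\epsilon$ on a concentric disc of radius $c\,\epsilon\varrho(s)/\log t(\gamma(s))$. So the refinement multiplies $D$ by at most $C\log Z$, where $Z$ is now defined using $t$. This preserves \eqref{short}.

\emph{Step 2: if every $H_\lambda$ is the zero germ, then $H=0$.} We may take $\Omega$ connected, so that all $H_\lambda$ vanish on it. After shrinking $\Omega$, we have $\re t>0$ and $\|H\|\leq\exp(-\frac12e^{\kappa\re t})$ there.

Let $\gamma$ be a $t$-curve in $\Omega$, and let $e^{-M(s)}$ be the supremum of $\|H\circ\gamma\|$ on the disc of radius $\varrho(s)/8$ about $s$. If $s\leq s'\leq s+\varrho(s)/8$, this disc lies in the disc of radius $\varrho(s')/2$ about $s'$. The three circles theorem then gives $M(s')\leq3M(s)$. A full step of this kind increases $D$ by at least $1/9$, so
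\[
M(s)\leq3^{9D(s)+1}M(0).
\]
On the other hand, whenever $t(\gamma(s))=Z(s)$, Harnack's inequality for $\re t$ gives $M(s)\geq\frac12e^{\kappa Z(s)/2}$. In view of \eqref{short}, this forces $M(0)=\infty$. So $H$ vanishes on an open subset of $\Omega_\R$, and hence as a germ.

\emph{Step 3: the axioms.} The bounds \eqref{series} persist, on a smaller $\Omega$ and with a new $C$, if $\kappa$ is decreased or $\vartheta$ is increased. Thus $\G'(B)$ is a vector space containing $\G(B)$, and it is stable under multiplication by $ce^{\lambda t}$, for $c\in K$ and $\lambda\in\R$. After increasing $\vartheta$, we have
\begin{align}\label{tail}
\sum_{0<\lambda\leq\ell}\|H_\lambda\|e^{-\vartheta\lambda\re t}\to0 .
\end{align}
Indeed, \eqref{series} controls the large exponents, and each of the finitely many remaining coefficients is bounded by $e^{o(|t|)}$.

If $H\neq0$, then by Step 2 there is a least $\lambda_0$ with $H_{\lambda_0}\neq0$. Write $H_{\lambda_0}=ch$ as in (S4). Applying \eqref{tail} to $c^{-1}e^{\lambda_0t}H$, we see that this germ tends to $\lim h\neq0$. This proves (S4), the assertions about limits and roots in (S2), and the bound on scalars.

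Suppose that $H$ converges and that $\Psi$ is holomorphic near its limit. Then $\lambda_0\geq0$, and $H_0$ has the same limit. Substitute the series for $H-H_0$ into the Taylor series of $\Psi$ at $H_0$. Each coefficient is a finite linear combination of terms $d^n_{H_0}\Psi(H_{\lambda_1},\dots,H_{\lambda_n})$. These lie in the old system by (S4) and (S5), and are holomorphic on a common member of the filter. By \eqref{tail} and Cauchy's estimates, the first bound in \eqref{series} holds for the new series. If only the terms with $\lambda\leq\ell$ are substituted, the resulting terms with exponent greater than $\ell$ sum to $O(e^{-(1-\vartheta)\ell\re t})$. This gives the second bound, and proves (S5).

Closure under products and inverses follows from (S4) and (S5). The rest of (S3) is clear.
\end{proof}

\subsection{Proof of Theorem \ref{loj}}
We use induction on $k$. Let $k\geq1$, and suppose that along some sequence
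\begin{align}\label{bad}
f\neq0,\qquad|\p_vf|+\sum_j|T_j\p_{T_j}f|\leq C|f| .
\end{align}
By Gaussian elimination, the span of the sequences $T_j$, modulo bounded sequences, has a basis of positive sequences $1\ll t_1\ll\dots\ll t_n$. Thus
\[
T_j=\sum_la_{jl}t_l+w_j,
\]
with $w_j$ bounded. For each $j$, the last nonzero $a_{jl}$ is positive. We are free to change each $t_l$ by a bounded sequence.

Start with the system of constants, and adjoin $t_1$ by Lemma \ref{adjoin}, with $\varphi=0$. The filter is generated by the half-planes $\re\zeta>R$. The curves $\zeta_0+s$ show that $t_1=e^\zeta$ is a scale. Apply Lemma \ref{exp} with $t=t_1$.

Suppose that Lemma \ref{exp} has been applied with $t_{l-1}$. If $t_l-\varphi$ is bounded for some real $\varphi\in K$, replace $t_l$ by $\varphi$. Otherwise adjoin $t_l$; then $|t_l-\varphi|\to\infty$ for all real $\varphi$ in the old field. In either case every scalar is bounded by $e^{C|t_{l-1}|}|t_l|^C=e^{o(|t_l|)}$. So Lemma \ref{exp} applies with $t=t_l$.

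Suppose that $a=a_{jl}$ is the last nonzero coefficient of $T_j$, and let $\Sigma=\sum_{l'<l}a_{jl'}t_{l'}$. For any fixed disc $\mathbb D$, the function
\[
w\mapsto N_j(at_l+\Sigma+w)
\]
belongs to the new $\G(H^\infty(\mathbb D,B))$. Indeed, the coefficient of $e^{-a\lambda t_l}$ is
\[
e^{-\lambda(\Sigma+w)}P_\lambda(at_l+\Sigma+w),
\]
which lies in the preceding system. Since $\Sigma=o(t_l)$, Definition \ref{admissible} gives \eqref{series} with $\vartheta=3/4$ and $\kappa$ small.

After the last stage, adjoin the $w_j$ and the coordinates of $v$. The element $t=t_n$ is still a scale. By (S5), $f$ and its first derivatives, evaluated at $(v(y),T(y))$, lie in $K$. By (S2), there is $\Omega\in\F$ on which \eqref{bad} holds with a larger constant, $|v|<1$, and $\re T_j>0$. Along a $t$-curve in $\Omega$, the Schwarz lemma bounds $|dv/ds|$ and $|d\log T_j/ds|$ by $C/\varrho$. Hence, for large $s$,
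\[
\big|\log|f(\gamma(s))|\big|\leq C(1+D(s))\leq(\log Z(s))^{C'}.
\]
This also applies to every smaller $\Omega$. So for each $\epsilon>0$, the element $fe^{\epsilon t}$ of $K$ is unbounded on every member of $\F$. By (S2), it tends to infinity along the original sequence.

At least one $T_j$ is comparable to $t$. For all such $j$, replace $N_j(T_j)$ by $N_j(\infty)$. This changes $f$, $\p_vf$ and the remaining $T_{j'}\p_{T_{j'}}f$ by $O(te^{-ct})$, which is $o(f)$. So \eqref{bad} holds, along a subsequence, for a function of fewer lengths. This contradicts the induction hypothesis. \qed

\section{Solution of the Ricci-flat equation modulo obstructions}\label{reduction}

We return to the metrics $\hat g_i$. The goal of this section is the following.

\begin{prop}\label{small}
We have $\A(\hat g_i)=o(\eps_i^2)$.
\end{prop}

\subsection{Function spaces and gauge}
Remove from each $X_\alpha$ the balls $r<\rho$ about its singular points and, unless $\alpha$ is the root, the region $r>1/\rho$. Let $X^\rho$ be the disjoint union of the resulting manifolds with boundary, with the metric $g^0$ given by the $g_\alpha$. Let $M^T$ be obtained by joining these pieces with a cylinder $[-T_j,T_j]$ for each edge $j$.

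The root has scale $1$, and if $j$ joins $\alpha$ to its child $\alpha'$, we set $\eps_{\alpha'}=\rho^2e^{-2T_j}\eps_\alpha$. On each piece, metrics are divided by the square of its scale. On a neck, they are written as a constant multiple of $g_{euc}+u$, the constant being determined by the adjacent scales. Tensors are measured in local Sobolev norms at the local length scale, with the weight $w$ on the necks and $r^{-\beta}$ on the end of the root.

Theorem \ref{tree} and Lemma \ref{coords} identify the manifold carrying $\hat g_i$ with $M^{T_i}$, where every $T_{j,i}\to\infty$, and $\hat g_i\to g^0$ on $X^\rho$. Since $\delta<\delta_0$, on each neck $\|u\|_w\leq C\rho^{\delta_0}$ and the datum $c$ tends to $0$.

On the regular part of $X_\alpha$, define a connection $\nabla^0$ by cutting off the Christoffel symbols of $g_\alpha$ in the harmonic charts on the ends. Here the ends include the punctured neighborhoods of singular points. For $\rho$ small, $\nabla^0$ extends to $M^T$ as the flat connection on the necks. Put
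\[
V(g)^c=g^{ab}(\Gamma^c_{ab}-\Gamma^{0\,c}_{ab}).
\]
Then $V(g^0)=0$, and on the necks this is the earlier definition.

\begin{lem}\label{gauge}
There is a finite-dimensional space $E$ of smooth compactly supported vector fields on the regular parts of the $X_\alpha$, and there are diffeomorphisms $\psi_i$, tending to the identity in the weighted norms, such that $e_i=V((\psi_i)_*\hat g_i)$ lies in $E$ and tends to $0$.
\end{lem}
\begin{proof}
Let $\tau(\psi)$ be the tension field of $\psi:(M^{T_i},\hat g_i)\to(M^{T_i},\nabla^0)$. We must solve $\tau(\psi)+e\circ\psi=0$, where $\psi=\exp^{\nabla^0}\xi$. At $(\xi,e)=0$ the left side is $-V(\hat g_i)$, which vanishes on the necks and tends to $0$ in norm. The nonlinear terms satisfy uniform quadratic estimates. So it suffices to find a uniformly bounded right inverse of the linearization $J_i\xi+e$.

On $X_\alpha$, the limit $J_\alpha$ of $J_i$ is elliptic, and on each end it is the scalar Laplacian acting on components. Its indicial roots are integers. It is therefore Fredholm for the weights $r^{1+\delta}$ at singular points and $r^{1-\delta}$ at infinity, with $r^{1-\beta}$ at infinity for the root \cite{LM}. Choose $E$ to complement the ranges.

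Given a source on $M^{T_i}$, split it near the midpoints of the necks and solve modulo $E$ on each $X_\alpha$. Cut off each solution at a distance $R$ beyond the midpoint. There the solution continues to decay while $w$ increases, so the error has relative norm at most $Ce^{-2\delta R}+o(1)$. For $R$ and $i$ large, a Neumann series gives the right inverse.
\end{proof}

We apply the lemma with more than $q+2$ derivatives, and replace $\hat g_i$ by $(\psi_i)_*\hat g_i$. The preceding bounds persist, and $\A(\hat g_i)$ is unchanged, by \eqref{variation} and the Bianchi identity. Decrease $\rho$ so that the elements of $E$ are supported away from the necks and from collars of $\p X^\rho$, and so that Proposition \ref{neck} applies on every neck.

\subsection{Lyapunov--Schmidt reduction}
Let $\mathcal H$ be the Hilbert space of triples $\mathsf x=(h,c,e)$. Here $e\in E$, $c$ consists of one constant datum for each neck, and $h$ is a symmetric tensor on $X^\rho$ in the weighted $H^q$ space with decay rate $\beta'=\beta-\frac14$. Note that $\beta'>\frac{m-2}2$.

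The Cauchy data of $g^0+h-g_{euc}$ on $\p X^\rho$ split as in Section \ref{necksec}. Let $I(h)$ denote the components $(a,b)$, and $I'(h)$ the components corresponding to the response. For $N=(N_j)$, with each $N_j$ in the space $H^\infty(\mathbb B)$ of the $j$th neck, put $g=g^0+h$ and
\[
\Phi(\mathsf x,N)=(\Phi_1,\Phi_2)=\Big(Ric(g)-\tfrac12\Lie_{V(g)-e}\,g,\ \ I'(h)-N(I(h),c)\Big).
\]
This map is holomorphic in $(\mathsf x,N)$. Write $N(T)=(N_j(T_j))$ for the responses given by Proposition \ref{neck}. The equation $\Phi_2(\mathsf x,N(T))=0$ says that $g$ and the neck solutions with data $(I(h),c)$ fit together to form a $C^1$ metric on $M^T$.

The metric $\hat g_i$ defines a point $\mathsf x_i$, and $\mathsf x_i\to0$. On the necks it solves $Lu=Q(u)+F$ with $\|F\|_w=O(\eps^2)$, by \eqref{deturck}. Propositions \ref{extension} and \ref{neck} give
\begin{align}\label{almost}
\Phi(\mathsf x_i,N(T_i))=O(\eps^2).
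\end{align}
In particular $\Phi(0,N(\infty))=0$. Let $d\Phi$ be the derivative in $\mathsf x$ at this point.

We claim that $d\Phi$ has finite-dimensional kernel and closed range if $\rho$ is small. For $h$ supported in a unit collar of $\p X^\rho$, the estimate \eqref{linear}, with $l=0$ and $t_*$ at the boundary, gives
\[
\|h\|_{H^q}\leq C\big(\|Lh\|_{H^{q-2}}+|I'(h)|\big),
\]
with $C$ independent of $\rho$. The linearizations of $Q$ and of $N(\infty)$ are $O(\rho^{\delta_0})$ there, so they can be absorbed. Together with interior estimates and the weighted estimate on the end, this bounds $\|\mathsf x\|$ by $C\|d\Phi(\mathsf x)\|$ plus a compact term. The claim follows. Moreover $d\Phi_2$ is onto, because Cauchy data can be prescribed freely.

Let $\pi$ be the orthogonal projection onto $\ker d\Phi$, and let $\Pi$ be the orthogonal projection onto the closed subspace $d\Phi_1(\ker d\Phi_2)$. Then $(\Pi\Phi_1,\Phi_2,\pi)$ has invertible derivative. The implicit function theorem gives a holomorphic solution $\mathsf x(v,N)$ of
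\[
\Pi\Phi_1=0,\qquad\Phi_2=0,\qquad\pi\mathsf x=v,
\]
for $v$ near $0$ in $\ker d\Phi$ and $N$ near $N(\infty)$. For real $v$ and $T$, the point $\mathsf x(v,N(T))$ determines a metric $g_{v,T}$ on $M^T$. It is $C^1$ and piecewise $C^2$, which suffices for \eqref{variation}. Put
\[
f(v,T)=\A(g_{v,T}).
\]

\begin{lem}\label{shape}
The function $f$ has the form required in Theorem \ref{loj}.
\end{lem}
\begin{proof}
On a neck, $Ric=\frac12\Lie_Vg$, so the scalar curvature is $\operatorname{div}V$. Its integral is a flux through $\p X^\rho$, which is determined by $h$. Hence
\[
f=\sum_\alpha\eps_\alpha^{m-2}\A_\alpha\big(\mathsf x(v,N(T))\big),
\]
where each $\A_\alpha$ is holomorphic near $0\in\mathcal H$. Each $\eps_\alpha$ is a polynomial in the $e^{-T_j}$, and the pairs $(N_j(T_j),e^{-T_j})$ are admissible. The limiting value of $f$ is $\A(g_X)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
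Let $v_i=\pi\mathsf x_i$, so that $v_i\to0$. By \eqref{almost} and the inverse function theorem, $\mathsf x_i-\mathsf x(v_i,N(T_i))=O(\eps^2)$. By Proposition \ref{neck}, the metrics $\hat g_i$ and $g_{v_i,T_i}$ also differ by $O(\eps^2w)$ on the necks.

Let $r$ denote the local length scale on $M^{T_i}$. Every metric on the segment between these two metrics satisfies $|Ric|\leq C\eps^2r^{-2}$, with an extra factor $r^{-\beta'}$ on the end. For $r_1\leq1$,
\begin{align}\label{volume}
\int_{r\leq r_1}r^{-2}\,dV\leq Cr_1^{m-2}.
\end{align}
The variation $\p_vg_{v,T}$ is bounded, and is $O(r^{-\beta'})$ on the end. So \eqref{variation} gives, at $(v_i,T_i)$,
\[
f=\A(\hat g_i)+O(\eps^4),\qquad\p_vf=O(\eps^2).
\]

Next vary $T_j$, identifying the manifolds by \eqref{contour}. By admissibility and Proposition \ref{neck}(1), the derivatives of $h$ and of all the neck solutions are $O(e^{-\delta T_j/2})$. The scale factors and the parametrization change only on the part $s\leq1$ of the $j$th neck and on the subtree attached to it. On that region the variation of the metric is bounded and $r\leq Ce^{-T_j}$. By \eqref{variation} and \eqref{volume},
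\[
\p_{T_j}f=O(\eps^2e^{-\delta T_j/2}).
\]
Lemma \ref{shape} and Theorem \ref{loj} now give $f(v_i,T_i)=o(\eps^2)$.
\end{proof}

\section{Completion of proofs}\label{completion}

\begin{proof}[Proof of Theorem \ref{main}]
The computation in Proposition \ref{limit} shows that $\eps_i^{-2}\A(\hat g_i)$ tends to $-\frac{m+2}{6(m-2)}$ times the left side of \eqref{obstruction}. By Proposition \ref{small}, this limit is zero. The last assertion follows because $\|o\|_{L^2}>0$, by Lemma \ref{olem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By \cite{CN}, a bound on $|Ric|$ and a lower bound on the volume of a unit ball in a complete $4$-manifold give a bound on the $L^2$ norm of the curvature on that ball. By \cite{And,BKN}, the limit is then an Einstein orbifold with isolated singular points. The sequence is a desingularization at each of them, so Theorem \ref{main} applies.
\end{proof}

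Finally we verify Example \ref{calabi}. By \cite[Section 2]{MV}, the decaying infinitesimal Einstein deformations of the Calabi metric form a one-dimensional space, and $o_\infty$ is a nonzero multiple of $-g_{euc}+n(\theta\otimes\theta+J\theta\otimes J\theta)$. By \eqref{onorm}, the identity \eqref{obstruction} becomes
\[
n\overline W+\frac{3(m-2)(n-1)}{(m-1)(m+2)}\Lambda=0,
\]
where $\overline W$ is the mean of $W(\theta,J\theta,\theta,J\theta)$ over the sphere. The fourth moments of the sphere and the first Bianchi identity give
\[
\overline W=\frac{R+\frac32\inn{\mathcal R(\omega),\omega}}{m(m+2)}-\frac R{m(m-1)} .
\]
Substituting $m=2n$ and $\Lambda=R/m$ gives \eqref{mv}.

\begin{thebibliography}{BKN}
\bibitem[And]{And} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. \textbf{2} (1989).
\bibitem[AC]{AC} M. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. \textbf{1} (1991).
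\bibitem[Ban]{Ban} S. Bando, \emph{Bubbling out of Einstein manifolds}, T\^ohoku Math. J. \textbf{42} (1990); correction and addition, same volume.
\bibitem[BKN]{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989).
\bibitem[Biq]{Biq} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013).
\bibitem[BH]{BH} O. Biquard and H.-J. Hein, \emph{The renormalized volume of a 4-dimensional Ricci-flat ALE space}, arXiv:1901.03647.
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).
\bibitem[CL]{CL} R. Cluckers and L. Lipshitz, \emph{Fields with analytic structure}, J. Eur. Math. Soc. \textbf{13} (2011).
\bibitem[Col]{Col} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).
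\bibitem[DO]{DO} A. Deruelle and T. Ozuch, \emph{A \L ojasiewicz inequality for ALE metrics}, arXiv:2007.09937.
\bibitem[Il]{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{12} (1985).
\bibitem[\L oj]{Loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES notes, 1965.
\bibitem[MV]{MV} P. Morteza and J. Viaclovsky, \emph{The Calabi metric and desingularization of Einstein orbifolds}, arXiv:1610.02428.
\bibitem[OAI]{OAI} OpenAI, \emph{Path selection and an elliptic inequality on degenerating Ricci-flat trees}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[Oz1]{Oz1} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds, I}, Geom. Topol. \textbf{26} (2022).
\bibitem[Oz2]{Oz2} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds, II}, Geom. Topol. \textbf{26} (2022).
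\bibitem[Oz3]{Oz3} T. Ozuch, \emph{Integrability of Einstein deformations and desingularizations}, arXiv:2105.13193.
\bibitem[WY]{WY} B. Wang and H. Yin, \emph{Curvature at the infinity of asymptotically flat Einstein manifold}, arXiv:2508.16288.
\bibitem[Yao]{Yao} Y. Yao, \emph{Resolution of compact Einstein orbifolds in general dimensions}, arXiv:2603.14929.
\end{thebibliography}
\end{document}
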